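\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Hi}{H^{\infty}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tco}{\tau_{\operatorname{co}}}
\newcommand{\out}{\operatorname{out}}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[On tightness and preduals of $\Hi$]{On tightness and preduals of $\Hi$ in several complex variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Ando, the space of bounded holomorphic functions on the unit disc has exactly one isometric predual. We decide whether this extends to bounded domains in $\C^{n}$. It does for the polydisc, the ball and every bounded domain with $C^{2}$-boundary, where the functionals of an arbitrary predual turn out to be tight for the compact-open topology. It fails in general: in each dimension $n\geq 2$ there is a bounded pseudoconvex domain $\Omega$ such that $\Hi(\Omega)$ has continuum many pairwise non-isometric preduals. For this we show that, given any separable Banach space $X$, the algebra $\Hi(\D^{2}\times B_{X})$ is isometrically isomorphic to $\Hi(\Omega)$ for some pseudoconvex domain $\Omega\subset\D^{2}$.
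\end{abstract}
\maketitle

\section{Introduction}

Many Banach spaces of bounded functions are dual spaces, and it is a classical problem to decide whether their norm determines their weak$^{\ast}$-topology. This is so for $L^{\infty}$ and all other von Neumann algebras, whereas $\ell^{1}$ has many non-isometric preduals, see the survey \cite{godefroy}. Ando \cite{ando} proved that the space $\Hi(\D)$ of bounded holomorphic functions on the unit disc has only one predual (cf.~\cite{wojtaszczyk}). His theorem has been extended to duals of separable L-embedded spaces \cite{pfitzner}, to non-commutative $\Hi$-algebras \cite{ueda}, to free semigroup algebras \cite{davidsonwright} and to multiplier algebras of complete Nevanlinna--Pick spaces \cite{kennedyyang}.

The space $\Hi(\Omega)$ has a canonical predual for every domain $\Omega$, even in infinite dimensions, see \cite{mujica,adgm}. Whether it is the only one for a bounded domain $\Omega\subset\C^{n}$, $n\geq 2$, has remained open, to our knowledge even for the ball and the polydisc. The closest result that we know of is the one of Kennedy and Yang \cite{kennedyyang}. On the ball it applies to the multipliers of the Drury--Arveson space, which form a proper subalgebra of $\Hi$ with a larger norm. The classical proof for the disc uses the peak sets of Amar and Lederer \cite{amarlederer}. These are obtained by harmonic conjugation, which is not available in several variables.

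In this paper we answer the question. The predual is unique, even as a subspace of $\Hi(\Omega)'$, for the ball, the polydisc and every bounded domain with $C^{2}$-boundary, pseudoconvex or not (Corollary \ref{cor:unique}). On the other hand, for every $n\geq 2$ there is a bounded pseudoconvex domain in $\C^{n}$ with continuum many pairwise non-isometric preduals (Theorem \ref{thm:nonunique}). No such bounded domain exists for $n=1$.

We use a tightness criterion from the work of Kruse and Schwenninger on bi-continuous semigroups \cite[Propositions 3.16, 3.18]{ks}. For a coarser topology that is metrisable on the unit ball, they pass from convergence along bounded sequences to continuity for the mixed topology, and on to \emph{tightness} estimates of the form $p(Tx)\leq C\widetilde{p}(x)+\eps\|x\|$. We apply this to the functionals of an unknown predual of $\Hi(\Omega)$. The canonical predual consists of the functionals that are tight on compact sets. We show that the functionals of any predual are tight on every non-empty set $\{|h|>c\}$, $h\in\Hi(\Omega)$, and then use the geometry of $\Omega$ to get from these sets to compact ones. A main ingredient is the automatic weak$^{\ast}$-continuity of multiplication, due to Blecher and Magajna \cite{blechermagajna}. In the counterexample a similar passage from sequences to uniform estimates confines each step of an infinite construction to a compact set, so that later steps do not spoil it.

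Section \ref{sect:notions} contains the facts on preduals and tightness that we need. In Section \ref{sect:tight} we derive two sufficient conditions for uniqueness, Theorems \ref{thm:smooth} and \ref{thm:ideal}. In Section \ref{sect:domains} we realise $\Hi(\D^{2}\times B_{X})$ on a domain in $\C^{2}$ for every separable Banach space $X$, Theorem \ref{thm:realise}. The results announced above are deduced in Section \ref{sect:applications}, where we also obtain a bounded pseudoconvex domain for which $\Hi$ fails the approximation property.

\section{Notions and preliminaries}\label{sect:notions}

All vector spaces are complex. We write $X'$ for the dual and $B_{X}$ for the open unit ball of a Banach space $X$, and set $\D:=B_{\C}$. A domain is a non-empty connected open set. For an open subset $U$ of a Banach space, $\Hi(U)$ is the algebra of bounded holomorphic functions on $U$ with the supremum norm $\|\cdot\|$, and $\tco$ is the compact-open topology. We put $p_{S}(f):=\sup_{z\in S}|f(z)|$.

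\begin{defn}[cf.~\cite{godefroy}]
A \emph{predual} of a Banach space $A$ is a closed subspace $Y\subset A'$ such that the canonical map $A\to Y'$ is an isometric isomorphism. A predual is \emph{unique} if every other predual is isometrically isomorphic to it, and \emph{strongly unique} if there is no other predual.
\end{defn}

\begin{rem}\label{rem:predual}
\begin{enumerate}
\item[(a)] Every Banach space whose dual is isometrically isomorphic to $A$ is isometrically isomorphic to a predual of $A$. Two preduals $Y_{1}\subset Y_{2}$ coincide by the Hahn--Banach theorem.
\item[(b)] The closed unit ball of $\Hi(U)$ is $\tco$-compact. Hence the functionals that are $\tco$-continuous on it form a predual $G(U)$, see \cite{ng,mujica}. A bounded net converges in $\sigma(\Hi(U),G(U))$ if and only if it converges pointwise.
\item[(c)] The \emph{mixed topology} $\gamma:=\gamma(\|\cdot\|,\tco)$ of \cite{wiweger} is the finest linear topology on $\Hi(U)$ that agrees with $\tco$ on norm-bounded sets, and $G(U)=(\Hi(U),\gamma)'$. The $\gamma$-null sequences are the norm-bounded $\tco$-null sequences by \cite[I.1.10 Proposition]{cooper}.
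\end{enumerate}
\end{rem}

\begin{defn}[{cf.~\cite[Definition 3.4]{ks}}]
Let $\Omega\subset\C^{n}$ be a domain and $\mathcal{S}=(S_{j})_{j\in\N}$ an increasing sequence of non-empty subsets of $\Omega$. We call $y\in\Hi(\Omega)'$ \emph{tight on} $\mathcal{S}$ if
\[
\forall\;\eps>0\;\exists\;j\in\N,\,C\geq 0\;\forall\;f\in\Hi(\Omega):\;|y(f)|\leq Cp_{S_{j}}(f)+\eps\|f\|.
\]
If $S_{j}=S$ for all $j$, we say that $y$ is tight on $S$. If the $S_{j}$ are compact and their interiors cover $\Omega$, we just say that $y$ is \emph{tight}.
\end{defn}

The next proposition is the form in which we use \cite[Propositions 3.16, 3.18]{ks}. For functionals the proof is short.

\begin{prop}\label{prop:tight}
Let $\Omega$ and $\mathcal{S}$ be as above and $A:=\Hi(\Omega)$.
\begin{enumerate}
\item[(a)] A functional $y\in A'$ is tight on $\mathcal{S}$ if and only if $y(f_{k})\to 0$ for every bounded sequence $(f_{k})$ in $A$ that tends to zero uniformly on each $S_{j}$.
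\item[(b)] $G(\Omega)$ is the space of tight functionals.
\item[(c)] If $Y$ is a predual of $A$ and every $\gamma$-null sequence has a $\sigma(A,Y)$-null subsequence, then $Y=G(\Omega)$.
\end{enumerate}
\end{prop}
\begin{proof}
(a) The condition is clearly necessary. If $y$ is not tight on $\mathcal{S}$, there are $\eps>0$ and $f_{k}$ with $\|f_{k}\|=1$ and $|y(f_{k})|>kp_{S_{k}}(f_{k})+\eps$. Then $p_{S_{k}}(f_{k})\leq\|y\|/k$, but $y(f_{k})$ does not tend to zero.

(b) A tight functional is $\tco$-continuous on the unit ball by its defining estimate. The converse follows from (a).

(c) Applying the assumption to subsequences, we see that every $\gamma$-null sequence is $\sigma(A,Y)$-null. Thus $Y\subset G(\Omega)$ by (a) and (b), and Remark \ref{rem:predual} (a) gives equality.
\end{proof}

\section{Multiplication, slices and tightness}\label{sect:tight}

In this section $\Omega\subset\C^{n}$ is a domain, $A:=\Hi(\Omega)$ and $Y$ is an arbitrary predual of $A$. We begin with a special case of the theorem of Blecher and Magajna, and include a proof that does not need operator spaces.

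\begin{prop}[\cite{blechermagajna}]\label{prop:mult}
For every $h\in A$ the map $f\mapsto hf$ is $\sigma(A,Y)$-continuous.
\end{prop}
\begin{proof}
Let $\mathcal{U}$ be an ultrafilter on a set $I$, and let $\Theta\colon\ell^{\infty}(I;A)\to A$ assign to a bounded family its $\sigma(A,Y)$-limit along $\mathcal{U}$. This is a linear contraction that fixes constant families. By the Krein--\v{S}mulian theorem it suffices to show that $\Theta(hF)=h\Theta(F)$ for all $F\in\ell^{\infty}(I;A)$.

We regard $A$ as a uniform algebra on its maximal ideal space $\mathfrak{M}$. Let $x$ belong to the Choquet boundary of $A$, i.e.~$\delta_{x}$ is the only Radon probability measure on $\mathfrak{M}$ that represents $x$. The functional $F\mapsto\Theta(F)(x)$ is unital and has norm one. So it extends to a state $\omega$ of the commutative $C^{\ast}$-algebra $\ell^{\infty}(I;C(\mathfrak{M}))$. The restriction of $\omega$ to the constant families is a representing measure of $x$, whence $\omega(|h-h(x)|^{2})=0$. The Cauchy--Schwarz inequality yields $\omega(hF)=h(x)\omega(F)$. Thus $\Theta(hF)$ and $h\Theta(F)$ agree on the Choquet boundary. They are equal because every element of $A$ attains its norm there, see \cite[Section 6]{phelps}.
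\end{proof}

\begin{defn}
A \emph{slice} of $\Omega$ is a non-empty set of the form $\{z\in\Omega\;|\;|h(z)|>c\}$ with $h\in A$ and $c>0$.
\end{defn}

\begin{prop}\label{prop:slice}
Every $y\in Y$ is tight on every slice of $\Omega$.
\end{prop}
\begin{proof}
Let $S=\{|h|>c\}$ be a slice, $\|f_{k}\|\leq 1$ and $p_{S}(f_{k})\to 0$. Let $f$ be a $\sigma(A,Y)$-cluster point of $(f_{k})$. For $m\in\N$ the function $h^{m}f$ is a cluster point of $(h^{m}f_{k})_{k}$ by Proposition \ref{prop:mult}, so
\[
\|h^{m}f\|\leq\limsup_{k\to\infty}\|h^{m}f_{k}\|\leq c^{m}.
\]
Hence $|f(z)|\leq(c/|h(z)|)^{m}$ for all $z\in S$ and $m\in\N$. Therefore $f$ vanishes on the open set $S$, and thus on $\Omega$. As the closed unit ball is $\sigma(A,Y)$-compact, $(f_{k})$ is $\sigma(A,Y)$-null. Now we apply Proposition \ref{prop:tight} (a).
\end{proof}

To get from slices to compact sets, we split a $\gamma$-null sequence into two sequences, each of which tends to zero uniformly on a slice. This use of the $\overline{\partial}$-equation is familiar from the work of Cole and Gamelin \cite{colegamelin}, where the word ``tight'' has a different meaning. We need the following estimate of Henkin and Romanov, see \cite[Chap.~V, \S2]{range}; for $n=1$ it is given by the Cauchy transform. Let $D\subset\C^{n}$ be a bounded convex domain with a $C^{2}$ defining function whose real Hessian is positive definite. Then there is $C\geq 0$ such that every smooth bounded $\overline{\partial}$-closed $(0,1)$-form $\alpha$ on $D$ can be written as
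\begin{equation}\label{eq:dbar}
\alpha=\overline{\partial}u\quad\text{with}\quad\|u\|_{C^{1/2}(\overline{D})}\leq C\sup_{D}|\alpha|.
\end{equation}
We say that $\Omega$ is \emph{of class $C^{2}$ near} $p\in\partial\Omega$ if, in a neighbourhood of $p$, it equals $\{\rho<0\}$ for a real $C^{2}$-function $\rho$ with $\nabla\rho(p)\neq 0$.

\begin{thm}\label{thm:smooth}
Let $\Omega$ be contained in an open Euclidean ball $B$ and be of class $C^{2}$ near some point $p\in\partial\Omega\cap\partial B$. Then $G(\Omega)$ is the strongly unique predual of $\Hi(\Omega)$.
\end{thm}
\begin{proof}
We may assume that $B$ is the unit ball. First, we construct a domain $D\supset\Omega$ as in \eqref{eq:dbar} that agrees with $\Omega$ near $p$. Set $\psi(z):=|z+p|^{2}-4$, which is negative on $B$, and normalise $\rho$ such that $\nabla\rho(p)=\nabla\psi(p)=4p$. Since $\Omega\subset B$, the real Hessian of $\rho$ at $p$ is at least $4\operatorname{id}$ on the tangent space. After replacing $\rho$ by $\rho+a\rho^{2}$ with large $a$, it is at least $3\operatorname{id}$ on the whole space. The Hessian of $\psi$ is $2\operatorname{id}$. Hence $\varphi:=\rho-\psi$ is convex and non-negative on a ball $\{|z-p|<2s\}$ in which $\rho$ defines $\Omega$. Moreover, $\varphi(z)=O(|z-p|^{2})$ and $\nabla\varphi(z)=O(|z-p|)$.

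For $\delta>0$ we choose a smooth $\theta\colon\R\to[0,1]$ with $\theta=1$ near $-\infty$, $\theta=0$ on $[\log s,\infty)$ and $|\theta'|,|\theta''|\leq\delta$, and put
\[
\widetilde{\rho}(z):=\psi(z)+\theta(\log|z-p|)\varphi(z),\quad z\in\C^{n}.
\]
The terms of its Hessian that contain a derivative of $\theta$ are $O(\delta)$, uniformly in $z$. So the Hessian is positive definite for small $\delta$. We have $\widetilde{\rho}=\rho$ near $p$, $\psi\leq\widetilde{\rho}\leq\rho$ for $|z-p|<2s$, and $\widetilde{\rho}=\psi$ elsewhere. Thus $D:=\{\widetilde{\rho}<0\}$ is bounded, contains $\Omega$, and satisfies $D\cap V=\Omega\cap V$ for an open neighbourhood $V$ of $p$.

Next, we choose $c_{0}<1$ such that $S_{0}:=\{z\in\Omega\;|\;\re\langle z,p\rangle<c_{0}\}$ is non-empty, and a smooth function $\chi$ with compact support in $V$ that vanishes on $S_{0}$ and equals $1$ near $p$. For $c_{1}<1$ close to $1$ we have $\chi=1$ on $S_{1}:=\{z\in\Omega\;|\;\re\langle z,p\rangle>c_{1}\}$, since $\Omega\subset B$. Both sets are slices, defined by the functions $e^{\mp\langle z,p\rangle}$.

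Now, let $(f_{k})$ be $\gamma$-null. The forms $f_{k}\overline{\partial}\chi$, extended by zero, are smooth, $\overline{\partial}$-closed and uniformly bounded on $D$, and they tend to zero locally uniformly on $D$. Let $u_{k}$ be the solutions from \eqref{eq:dbar}. By the Arzel\`a--Ascoli theorem we may pass to a subsequence such that $u_{k}\to u$ uniformly on $D$. Then $\overline{\partial}u=0$. Replacing $u_{k}$ by $u_{k}-u$, we may assume that $u=0$. On $\Omega$ we have
\[
f_{k}=(\chi f_{k}-u_{k})+((1-\chi)f_{k}+u_{k}).
\]
Both summands are bounded sequences in $A$. The first tends to zero uniformly on $S_{0}$, the second uniformly on $S_{1}$. By Propositions \ref{prop:slice} and \ref{prop:tight} (a) both are $\sigma(A,Y)$-null. Hence $Y=G(\Omega)$ by Proposition \ref{prop:tight} (c).
\end{proof}

The preceding theorem contains Ando's theorem, but it does not apply to the polydisc. For that case we use a second criterion, which asks for a solution of Gleason's problem at a single point.

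\begin{thm}\label{thm:ideal}
Suppose that the ideal $\{f\in\Hi(\Omega)\;|\;f(a)=0\}$ is algebraically finitely generated for some $a\in\Omega$. Then $G(\Omega)$ is the strongly unique predual of $\Hi(\Omega)$.
\end{thm}
\begin{proof}
Let $h_{1},\dots,h_{d}$ be generators and $m\in\N$. Iterating $A=\C+\sum_{i}h_{i}A$ shows that $J_{m}:=\sum_{|\alpha|=m}h^{\alpha}A$ has finite codimension in $A$. It is the range of the bounded operator $(g_{\alpha})\mapsto\sum_{|\alpha|=m}h^{\alpha}g_{\alpha}$, so it is norm-closed. This operator is an adjoint with respect to $Y$ by Proposition \ref{prop:mult}. The closed range theorem implies that $J_{m}$ is $\sigma(A,Y)$-closed.

The functionals $f\mapsto\partial^{\beta}f(a)$, $|\beta|<m$, vanish on the closed finite-codimensional subspace $J_{m}$ and therefore belong to $Y$. As $m$ is arbitrary, every $\sigma(A,Y)$-cluster point of a $\gamma$-null sequence has vanishing Taylor series at $a$, and so is zero. The claim follows from Proposition \ref{prop:tight} (c).
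\end{proof}

\section{Domains with a prescribed algebra}\label{sect:domains}

Sibony \cite{sibony} found a proper pseudoconvex subdomain of $\D^{2}$ whose bounded holomorphic functions all extend to $\D^{2}$. We construct subdomains whose bounded holomorphic functions extend to additional variables. The mechanism is that the graph of $\eps/P$, for a polynomial $P$, tends to $(\C^{2}\times\{0\})\cup(\{P=0\}\times\C)$ as $\eps\to 0$. In one variable such a degeneration underlies the study of discs with small holes by Zalcman \cite{zalcman} and Behrens \cite{behrens}. In two variables the components of $\{P=0\}\times\C$ meet each other, and we arrange that they form a fine grid.

We set $K:=\frac{1}{2}\overline{\D}^{2}$ and $\Sigma:=[0,1]\times\{0\}$. For the moment we fix $r\in(\frac{1}{2},1)$, and put $Q:=r\overline{\D}^{2}$ and $q:=(\frac{1+r}{2},0)$. We also fix a countable dense set $\mathcal{V}$ of complex directions in $\C^{2}$, and distinct complex affine lines $L_{1},L_{2},\dots$ such that
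\begin{enumerate}
\item[(i)] no $L_{j}$ meets $Q\cup\Sigma$, and no three of them have a common point,
\item[(ii)] for each $v\in\mathcal{V}$ the $L_{j}$ of direction $v$ are dense among the lines of direction $v$ that miss $Q$.
\end{enumerate}
They can be chosen one after the other. Indeed, the lines of a given direction are parametrised by $\C$, those missing $Q$ form an open set, and at each step only a segment and finitely many further parameters are excluded. Every point outside $Q$ lies on a line that misses $Q$ and is parallel to an axis, and hence on two lines that miss $Q$ and have different directions in $\mathcal{V}$. In particular, $\bigcup_{j}L_{j}$ is dense in $\C^{2}\setminus Q$. We write $L_{j}=\{\ell_{j}=0\}$ with affine $\ell_{j}$, and $P_{N}:=\ell_{1}\cdots\ell_{N}$.

\begin{defn}
Let $m\geq 0$ and let $W\subset\C^{2}\times\C^{m}$ be open. We set
\[
W^{\flat}:=\{z\in\C^{2}\;|\;(z,0)\in W\},\qquad W^{\out}:=\{(z,w)\in W\;|\;z\notin Q\}.
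\]
\begin{enumerate}
\item[(a)] $W$ is \emph{admissible} if $W^{\flat}$ contains $K$ and the segment $[0,q]$.
\item[(b)] $\mathcal{R}(W)$ is the set of all $f\in\Hi(W^{\flat})$ with $\|f\|\leq 1$ for which there is $F\in\Hi(W^{\out})$ with $\|F\|\leq 1$ and $F(z,0)=f(z)$ for $z\in W^{\flat}\setminus Q$.
\item[(c)] For $m\geq 1$, $N\in\N$, $\eps>0$ and a function $H$ on $W$ we put
\begin{align*}
W_{N,\eps}&:=\{(z,w')\in\C^{2}\times\C^{m-1}\;|\;P_{N}(z)\neq 0,\;(z,w',\eps/P_{N}(z))\in W\},\\
H_{N,\eps}(z,w')&:=H(z,w',\eps/P_{N}(z)),\quad (z,w')\in W_{N,\eps}.
\end{align*}
\end{enumerate}
\end{defn}

For $m=0$ the set $\mathcal{R}(W)$ is the closed unit ball of $\Hi(W)$. For fixed $N$ every compact subset of $W^{\flat}\setminus\{P_{N}=0\}$ lies in $(W_{N,\eps})^{\flat}$ once $\eps$ is small. In particular, $W_{N,\eps}$ is then admissible if $W$ is. The following proposition lets us remove one variable at the cost of a small error.

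\begin{prop}\label{prop:step}
Let $m\geq 1$, $W\subset\C^{2}\times\C^{m}$ be admissible and $\eta>0$. Let $\mathcal{F}$ be a $\tco$-compact set of holomorphic functions on $W$, none of which vanishes identically near $0$. Then for every sufficiently large $N$ there is $\eps(N)>0$ such that the following holds for $0<\eps<\eps(N)$.
\begin{enumerate}
\item[(a)] For every $f\in\mathcal{R}(W_{N,\eps})$ there is $\widetilde{f}\in\mathcal{R}(W)$ with $p_{K}(f-\widetilde{f})<\eta$.
\item[(b)] No function $H_{N,\eps}$, $H\in\mathcal{F}$, vanishes identically near $0$.
\end{enumerate}
\end{prop}
\begin{proof}
We write the points of $W$ as $(z,w)=(z,w',\lambda)$ with $\lambda\in\C$.

(a) Consider the following open subsets of affine hyperplanes:
\[
M_{0}:=W^{\out}\cap\{\lambda=0\},\qquad M_{j}:=W^{\out}\cap(L_{j}\times\C^{m}),\quad j\in\N.
\]
For $N\in\N\cup\{\infty\}$ an \emph{$N$-system} consists of holomorphic functions $f$ on $W^{\flat}$ and $F_{j}$ on $M_{j}$, for the integers $0\leq j\leq N$, all bounded by $1$, such that
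\[
F_{i}=F_{j}\;\text{ on }M_{i}\cap M_{j},\qquad F_{0}(z,0)=f(z)\;\text{ for }z\in W^{\flat}\setminus Q.
\]

\emph{Step 1. Let $N\in\N$, $\eps_{\nu}\to 0$ and $f_{\nu}\in\mathcal{R}(W_{N,\eps_{\nu}})$. Then a subsequence of $(f_{\nu})$ converges uniformly on $K$ to the first entry $f$ of an $N$-system.}

Set $\Pi(z,w',\lambda):=\lambda P_{N}(z)$. We identify $(W_{N,\eps_{\nu}})^{\out}$ with the hypersurface $T_{\nu}:=W^{\out}\cap\{\Pi=\eps_{\nu}\}$. So there are holomorphic $\Phi_{\nu}$ on $T_{\nu}$ with $|\Phi_{\nu}|\leq 1$ and
\begin{equation}\label{eq:witness}
\Phi_{\nu}(z,0,\eps_{\nu}/P_{N}(z))=f_{\nu}(z),\quad z\in(W_{N,\eps_{\nu}})^{\flat}\setminus Q.
\end{equation}
Let $T$ be the set of points that lie in exactly one of $M_{0},\dots,M_{N}$. Near such a point $\Pi$ is part of a coordinate system, in which $T$ and the $T_{\nu}$ are parallel polydiscs. We cover $T$ by countably many such charts. By Montel's theorem and a diagonal argument we may assume that there is a holomorphic $\Phi$ on $T$ with
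\begin{equation}\label{eq:limit}
\Phi_{\nu}(y_{\nu})\to\Phi(y)\quad\text{whenever}\quad T_{\nu}\ni y_{\nu}\to y\in T.
\end{equation}
By Riemann's extension theorem the restriction of $\Phi$ to $T\cap M_{j}$ extends to a holomorphic $F_{j}$ on $M_{j}$ with $|F_{j}|\leq 1$.

Let $y$ lie in exactly two of $M_{0},\dots,M_{N}$, say in $M_{i}$ and $M_{j}$. There are coordinates $(u,v,s)\in\C\times\C\times\C^{m}$ centred at $y$ in which $\Pi=uv$, $M_{i}=\{v=0\}$ and $M_{j}=\{u=0\}$. For small $\delta>0$ and large $\nu$ the function $u\mapsto\Phi_{\nu}(u,\eps_{\nu}/u,0)$ is holomorphic near the annulus $\eps_{\nu}/\delta\leq|u|\leq\delta$. Its means over the two boundary circles are therefore equal. By \eqref{eq:limit} they converge to the mean of $F_{i}(u,0,0)$ over $|u|=\delta$ and the mean of $F_{j}(0,v,0)$ over $|v|=\delta$, respectively. Thus $F_{i}(y)=F_{j}(y)$. Such points $y$ are dense in $M_{i}\cap M_{j}$ by (i), so $F_{i}=F_{j}$ on $M_{i}\cap M_{j}$.

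Along a further subsequence $(f_{\nu})$ converges locally uniformly on $W^{\flat}\setminus\{P_{N}=0\}$, which contains $K$. The limit extends to a holomorphic $f$ on $W^{\flat}$ with $|f|\leq 1$. By \eqref{eq:witness}, \eqref{eq:limit} and continuity we have $F_{0}(z,0)=f(z)$ on $W^{\flat}\setminus Q$.

\emph{Step 2. The first entry $f$ of an $\infty$-system belongs to $\mathcal{R}(W)$.}

The $F_{j}$, $j\geq 1$, define a function $F$ on the dense subset $M:=\bigcup_{j\geq 1}M_{j}$ of $W^{\out}$. Let $y\in W^{\out}$. By (ii) there are affine coordinates $(s,t)$ on $\C^{2}$, a polydisc $\Delta=\Delta_{1}\times\Delta_{2}\times\Delta_{3}$ about $y$ in the variables $(s,t,w)$ which is relatively compact in $W^{\out}$, and dense sets $\Lambda_{1}\subset\Delta_{1}$, $\Lambda_{2}\subset\Delta_{2}$ such that each of the sets
\begin{equation}\label{eq:grid}
\{s\}\times\Delta_{2}\times\Delta_{3},\quad s\in\Lambda_{1},\qquad\Delta_{1}\times\{t\}\times\Delta_{3},\quad t\in\Lambda_{2},
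\end{equation}
lies in some $M_{j}$, $j\geq 1$. By Cauchy's estimates $F$ is Lipschitz on these sets with a common constant. Hence it is Lipschitz on $\Lambda_{1}\times\Lambda_{2}\times\Delta_{3}$ and extends from there to a continuous $\widetilde{F}$ on $\Delta$, which agrees with $F$ on the sets \eqref{eq:grid}. The function $\widetilde{F}$ is holomorphic in $(t,w)$ for $s\in\Lambda_{1}$, and so for all $s\in\Delta_{1}$. Likewise it is holomorphic in $(s,w)$, and thus it is holomorphic on $\Delta$.

On every line $L_{j}$ at least one of the coordinates $s$, $t$ is non-constant. So the sets \eqref{eq:grid} cover a dense subset of $M_{j}\cap\Delta$, which gives $\widetilde{F}=F$ on $M\cap\Delta$. Since $M$ is dense, the local extensions fit together to a function $F\in\Hi(W^{\out})$ with $\|F\|\leq 1$. Finally, $M\cap M_{0}$ is dense in $M_{0}$, so $F=F_{0}$ on $M_{0}$ and $f\in\mathcal{R}(W)$.

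\emph{Step 3.} Suppose that for infinitely many $N$ assertion (a) fails for arbitrarily small $\eps$. For these $N$, Step 1 yields $N$-systems whose first entries have $p_{K}$-distance at least $\eta$ from $\mathcal{R}(W)$. Montel's theorem and a diagonal argument give an $\infty$-system with the same property. This contradicts Step 2.

(b) We choose a polydisc $\Delta\subset\C^{2}\setminus Q$ about $q$ and $\delta>0$ with $\Delta\times\delta\D^{m}\subset W$. Suppose that for infinitely many $N$ assertion (b) fails for arbitrarily small $\eps$, and fix such an $N$. Then there are $\eps_{\nu}\to 0$ and a convergent sequence $H^{\nu}\to H^{(N)}$ in $\mathcal{F}$ such that $H^{\nu}_{N,\eps_{\nu}}$ vanishes on the component $O_{\nu}$ of $W_{N,\eps_{\nu}}$ that contains $0$.

Let $p\in\Delta$ lie on exactly one of $L_{1},\dots,L_{N}$. We choose coordinates $(u,s)$ centred at $p$, with $u=P_{N}$, that map a neighbourhood $\Delta'\subset\Delta$ of $p$ onto a bidisc. The set
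\[
A_{\nu}:=\{z\in\Delta'\;|\;|P_{N}(z)|>\eps_{\nu}/\delta\}\times\delta\D^{m-1}
\]
is connected and lies in $W_{N,\eps_{\nu}}$. Fix $p'\in\Delta'$ with $P_{N}(p')\neq 0$. By admissibility $p'$ and $0$ lie in the same component of $W^{\flat}$, so they can be joined by a path in $W^{\flat}\setminus\{P_{N}=0\}$. For large $\nu$ this path lies in $(W_{N,\eps_{\nu}})^{\flat}$ and $(p',0)\in A_{\nu}$, whence $A_{\nu}\subset O_{\nu}$.

Let $w'\in\delta\D^{m-1}$ and $0<|\lambda|<\delta$, and let $z_{\nu}$ be the point with coordinates $(\eps_{\nu}/\lambda,0)$. Then $H^{\nu}(z_{\nu},w',\lambda)=0$ for large $\nu$, and so $H^{(N)}(p,w',\lambda)=0$. By continuity $H^{(N)}$ vanishes on $(L_{j}\cap\Delta)\times\delta\D^{m}$ for all $j\leq N$. A cluster point $H\in\mathcal{F}$ of the $H^{(N)}$ therefore vanishes on $\Delta\times\delta\D^{m}$. Thus it vanishes on the component of $W$ that contains $(q,0)$ and $0$, which is a contradiction.
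\end{proof}

We can now prove the main theorem of this section.

\begin{thm}\label{thm:realise}
Let $X\neq\{0\}$ be a separable Banach space. Then there are a pseudoconvex domain $\Omega\subset\D^{2}$ and a holomorphic map $g\colon\Omega\to B_{X}$ such that
\[
R\colon\Hi(\D^{2}\times B_{X})\to\Hi(\Omega),\quad RH(z):=H(z,g(z)),
\]
is an isometric algebra isomorphism.
\end{thm}
\begin{proof}
Let $X_{1}\subset X_{2}\subset\dots$ be non-zero finite-dimensional subspaces with dense union, $U:=\D^{2}\times B_{X}$ and $U_{k}:=\D^{2}\times B_{X_{k}}$. We choose $y_{k}\in U_{k}$ such that every point of a dense subset of $U$ occurs infinitely often. Let $\mathcal{B}_{k}$ be the closed unit ball of $\Hi(U_{k})$ and
\[
\mathcal{F}_{k}:=\{H\in\mathcal{B}_{k}\;|\;|H(y_{k})|\geq 1/k\}.
\]
This set is $\tco$-compact, and none of its members vanishes on a non-empty open set.

We construct radii $r_{k}\uparrow 1$, numbers $\delta_{k}>0$ with $\delta_{k+1}\leq\delta_{k}/2$, finite unions of lines $Z_{k}$, and rational maps $g_{k}\colon\C^{2}\setminus Z_{k}\to X_{k}$. We start with $r_{1}:=\frac{3}{4}$, $\delta_{1}:=\frac{1}{4}$, $Z_{0}:=\varnothing$ and $g_{0}:=0$. The set $Z_{k}$ will arise from $Z_{k-1}$ by adding lines that miss $r_{k}\overline{\D}^{2}\cup\Sigma$, and we will have
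\begin{equation}\label{eq:small}
\|g_{k}-g_{k-1}\|\leq\delta_{k}\quad\text{on }(r_{k}\overline{\D}^{2}\cup\Sigma)\setminus Z_{k-1}.
\end{equation}
In particular, $Z_{k}$ misses $K\cup\Sigma$ and $\|g_{k}\|\leq\frac{1}{2}$ there.

\emph{The $k$-th step.} Let $r_{k}$, $\delta_{k}$, $Z_{k-1}$ and $g_{k-1}$ be given. We use the notation of this section with $r:=r_{k}$. Let $x_{1},\dots,x_{m}$ be a basis of $X_{k}$. The map
\[
\Gamma(z,w):=\Bigl(z,\;g_{k-1}(z)+\sum_{i=1}^{m}w_{i}x_{i}\Bigr)
\]
is biholomorphic from an admissible open set $W\subset\C^{2}\times\C^{m}$ onto $(\D^{2}\setminus Z_{k-1})\times B_{X_{k}}$.

Let $f\in\mathcal{R}(W)$, with associated function $F\in\Hi(W^{\out})$. Then $F\circ\Gamma^{-1}$ is defined on $(\D^{2}\setminus(Q\cup Z_{k-1}))\times B_{X_{k}}$. It extends across $Z_{k-1}$ by Riemann's theorem, and then across $Q$ by Hartogs' theorem, i.e.~by a Cauchy integral in $z_{1}$. The extension $H$ belongs to $\mathcal{B}_{k}$ by the maximum principle. The identity $f=H(\cdot,g_{k-1})$ holds near $q$. As $K\cup[0,q]$ is a connected subset of $W^{\flat}$, it holds on $K$ as well.

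Starting from $W$ and $\{H\circ\Gamma\;|\;H\in\mathcal{F}_{k}\}$, we apply Proposition \ref{prop:step} $m$ times with $\eta:=1/(2km)$. This replaces $w_{m},\dots,w_{1}$ in turn by functions $\eps_{i}/P_{N_{i}}(z)$. We take each $\eps_{i}$ so small that admissibility is preserved and $\|\eps_{i}x_{i}/P_{N_{i}}\|\leq\delta_{k}/m$ on $Q\cup\Sigma$. Then
\[
g_{k}:=g_{k-1}+\sum_{i=1}^{m}\frac{\eps_{i}}{P_{N_{i}}}x_{i},\qquad Z_{k}:=Z_{k-1}\cup\bigcup_{i=1}^{m}\{P_{N_{i}}=0\}
\]
satisfy \eqref{eq:small}. The open set reached after the last substitution is
\[
\Omega_{k}:=\{z\in\D^{2}\setminus Z_{k}\;|\;\|g_{k}(z)\|<1\}.
\]
By part (b) of the proposition and the compactness of $\mathcal{F}_{k}$ we have
\[
c_{k}:=\min_{H\in\mathcal{F}_{k}}p_{K}(H(\cdot,g_{k}))>0.
\]
By part (a) every function in the closed unit ball of $\Hi(\Omega_{k})$ has $p_{K}$-distance at most $1/(2k)$ from $\{H(\cdot,g_{k-1})\;|\;H\in\mathcal{B}_{k}\}$. It follows that there is an open set $V_{k}\supset K$, relatively compact in $\Omega_{k}$, such that
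\begin{equation}\label{eq:approx}
\forall\;f\in\Hi(V_{k}),\,\|f\|\leq 1\;\;\exists\;H\in\mathcal{B}_{k}:\;p_{K}(f-H(\cdot,g_{k-1}))<1/k.
\end{equation}
Otherwise we could pick counterexamples on the members of an exhaustion of $\Omega_{k}$. By Montel's theorem they would have a limit in the closed unit ball of $\Hi(\Omega_{k})$ with distance at least $1/k$. We finish the step by choosing $r_{k+1}\in(\frac{1+r_{k}}{2},1)$ and $\delta_{k+1}\in(0,\delta_{k}/2]$ with
\begin{equation}\label{eq:choice}
\overline{V_{k}}\subset r_{k+1}\D^{2},\qquad 2\delta_{k+1}<1-\max_{\overline{V_{k}}}\|g_{k}\|,\qquad 4\delta_{k+1}<c_{k}.
\end{equation}

\emph{The domain.} The set $Z:=\D^{2}\cap\bigcup_{k}Z_{k}$ is a locally finite union of pieces of lines in $\D^{2}$. By \eqref{eq:small} the $g_{k}$ converge locally uniformly on $\D^{2}\setminus Z$ to a holomorphic map $g$ with values in $X$, and $\|g-g_{k}\|\leq 2\delta_{k+1}$ on $r_{k+1}\overline{\D}^{2}\setminus Z_{k}$. The open set
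\[
\widetilde{\Omega}:=\{z\in\D^{2}\setminus Z\;|\;\|g(z)\|<1\}
\]
is pseudoconvex, since $\D^{2}\setminus Z$ is pseudoconvex and $\|g\|$ is continuous and plurisubharmonic. It contains every $V_{k}$ by \eqref{eq:choice}. Let $\Omega$ be its component that contains $K$. Clearly, $R$ is a contractive homomorphism. It remains to show that it is injective and maps the closed unit ball onto the closed unit ball. We use that a holomorphic function bounded by $1$ on the unit ball of a Banach space is $2$-Lipschitz on the closed ball of radius $\frac{1}{2}$.

\emph{Injectivity.} Let $H\in\Hi(U)$ with $0<\|H\|\leq 1$. There is $k$ with $|H(y_{k})|\geq 1/k$, i.e.~$H|_{U_{k}}\in\mathcal{F}_{k}$. Then $p_{K}(RH)\geq c_{k}-4\delta_{k+1}>0$ by \eqref{eq:choice}.

\emph{Surjectivity.} Let $f\in\Hi(\Omega)$ with $\|f\|\leq 1$, and extend it by zero to $\widetilde{\Omega}$. By \eqref{eq:approx} there are $H_{k}\in\mathcal{B}_{k}$ with $p_{K}(f-H_{k}(\cdot,g_{k-1}))<1/k$. A subsequence converges locally uniformly on every $U_{l}$. For $s<1$ the functions $H_{k}$ are Lipschitz on $sU_{k}$ with a constant depending only on $s$. So the limit extends from $\bigcup_{l}U_{l}$ to a continuous function $H$ on $U$ with $|H|\leq 1$. It is holomorphic, because each closed affine disc in $U$ is a uniform limit of affine discs in the sets $U_{l}$. For $k>l$ we have
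\[
p_{K}(f-H_{k}(\cdot,g_{l}))\leq\frac{1}{k}+2\max_{K}\|g_{k-1}-g_{l}\|\leq\frac{1}{k}+4\delta_{l+1}.
\]
Letting first $k$ and then $l$ tend to infinity, we get $f=RH$ on $K$, and hence on $\Omega$.
\end{proof}

\section{Applications}\label{sect:applications}

We begin with the classical domains. Below we use twice that
\begin{equation}\label{eq:product}
\Hi(U\times V)=\Hi(V;\Hi(U))
\end{equation}
isometrically for an open subset $U$ of a Banach space and an open $V\subset\C^{d}$. This follows from Taylor expansion in the second variable and Cauchy's estimates.

\begin{cor}\label{cor:unique}
$\Hi(\Omega)$ has a strongly unique predual if $\Omega\subset\C^{n}$ is
\begin{enumerate}
\item[(a)] a bounded domain with $C^{2}$-boundary, or
\item[(b)] a finite product of Euclidean balls and bounded domains in $\C$, e.g.~the polydisc.
\end{enumerate}
\end{cor}
\begin{proof}
(a) We apply Theorem \ref{thm:smooth} at a point of $\overline{\Omega}$ of maximal Euclidean norm.

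(b) By Theorem \ref{thm:ideal} it suffices to find $a\in\Omega$ and bounded linear operators $R_{i}$ on $\Hi(\Omega)$ with $f=f(a)+\sum_{i}(z_{i}-a_{i})R_{i}f$. For a bounded domain in $\C$ we take the difference quotient at any point. For the unit ball and $a=0$ we take Leibenzon's operators $R_{i}f(z):=\int_{0}^{1}(\partial_{i}f)(tz)\,\mathrm{d}t$, which are bounded for the supremum norm, see \cite[Section 6.6]{rudin}. If two domains have such operators $R_{i}$ at $a$ and $R_{j}'$ at $b$, then so does their product, due to \eqref{eq:product} and
\[
f(z,w)-f(a,b)=\sum_{i}(z_{i}-a_{i})R_{i}(f(\cdot,w))(z)+\sum_{j}(w_{j}-b_{j})R_{j}'(f(a,\cdot))(w).\qedhere
\]
\end{proof}

Let us turn to non-uniqueness. We transfer a family of preduals of $\ell^{1}$ to $\Hi(B_{c_{0}})$. The idea that spaces with isometric duals often carry the same holomorphic functions is due to Cabello S\'anchez, Castillo and Garc\'ia \cite{ccg} and to Lassalle and Zalduendo \cite{lz}. With $c$ the space of convergent sequences, we set
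\[
E_{t}:=\{x\in c\;|\;\lim_{j\to\infty}x_{j}=tx_{1}\},\quad t\in[0,1].
\]

\begin{prop}\label{prop:c0}
\begin{enumerate}
\item[(a)] $\Hi(B_{E_{t}})$ is isometrically isomorphic to $\Hi(B_{c_{0}})$ for all $t\in[0,1]$.
\item[(b)] The spaces $G(B_{E_{t}})$, $t\in[0,1]$, are pairwise not isometrically isomorphic.
\end{enumerate}
\end{prop}
\begin{proof}
(a) Every finite sequence can be continued to an element of $E_{t}$ of the same norm. Hence the supremum over $B_{E_{t}}$ of a polynomial in finitely many coordinates does not depend on $t$. Together with the description of $c'$ this shows that $E_{t}'=\ell^{1}$ isometrically. As a closed hyperplane of $c$, the space $E_{t}$ is isomorphic to $c_{0}=E_{0}$.

By the theorem of Bogdanowicz and Pe{\l}czy\'nski, every continuous $k$-homogeneous polynomial on $c_{0}$ is a uniform limit on the unit ball of $k$-homogeneous polynomials in finitely many continuous linear functionals, see \cite[Chaps.~1, 2]{dineen}. The same then holds for $E_{t}$, and the functionals may be taken to be coordinates. So the continuous $k$-homogeneous polynomials on $E_{t}$ form the completion $\mathcal{P}_{k}$ of a normed space that does not depend on $t$. Via Taylor expansion, $\Hi(B_{E_{t}})$ is the space of bounded sequences $(f_{k})_{k\geq 0}$, $f_{k}\in\mathcal{P}_{k}$, for which the norm
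\[
\sup_{0<s<1}\;\sup_{B_{E_{t}}}\Bigl|\sum_{k=0}^{\infty}s^{k}f_{k}\Bigr|
\]
is finite. For fixed $s$ the series is a uniform limit of polynomials in finitely many coordinates, so this expression does not depend on $t$ either.

(b) First, we show that every multiplicative functional $0\neq y\in G(B_{E_{t}})$ is the evaluation at a point of $B_{E_{t}}$. The restriction of $y$ to $E_{t}'\subset\Hi(B_{E_{t}})$ is weak$^{\ast}$-continuous on the unit ball. So it is the evaluation at some $x\in E_{t}$ with $\|x\|\leq 1$. Choose $x'\in E_{t}'$ with $\|x'\|=1$ and $x'(x)=\|x\|$. The powers $(x')^{k}$ are bounded and tend to zero pointwise on $B_{E_{t}}$. Thus $\|x\|^{k}=y((x')^{k})\to 0$, i.e.~$\|x\|<1$. For $f\in\Hi(B_{E_{t}})$ and $s<1$ the function $f(s\,\cdot)$ is a uniform limit of polynomials in the coordinates, so $y(f(s\,\cdot))=f(sx)$. Letting $s\to 1$ gives $y(f)=f(x)$.

Now, suppose that $G(B_{E_{s}})$ and $G(B_{E_{t}})$ are isometrically isomorphic for some $s,t\in[0,1]$. The adjoint $T\colon\Hi(B_{E_{t}})\to\Hi(B_{E_{s}})$ is an isometric isomorphism and a weak$^{\ast}$-homeomorphism. By \cite{drw,nagasawa} a surjective linear isometry between uniform algebras is an algebra isomorphism multiplied by an invertible element $u$ with $\|u\|=\|u^{-1}\|=1$. Here $u$ is holomorphic and unimodular, hence constant, and we may assume that $T$ is multiplicative. By the first paragraph $Tf=f\circ\phi$ for a bijection $\phi\colon B_{E_{s}}\to B_{E_{t}}$. Both $\phi$ and $\phi^{-1}$ are bounded and weakly holomorphic, and thus holomorphic. Banach spaces with biholomorphically equivalent unit balls are isometrically isomorphic by the theorem of Kaup and Upmeier \cite{kaupupmeier}, so this applies to $E_{s}$ and $E_{t}$.

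The extreme points of the closed unit ball of $E_{t}'=\ell^{1}$ are the unimodular multiples of the unit vectors $e_{j}$, and $e_{j}\to te_{1}$ in $\sigma(\ell^{1},E_{t})$. Hence $t$ is the minimum of the norm on the weak$^{\ast}$-closure of the set of extreme points. This is an isometric invariant of $E_{t}$, so $s=t$.
\end{proof}

\begin{thm}\label{thm:nonunique}
For every $n\geq 2$ there is a pseudoconvex domain $\Omega\subset\D^{n}$ such that $\Hi(\Omega)$ has continuum many preduals, no two of which are isometrically isomorphic.
\end{thm}
\begin{proof}
Let $\Omega_{0}\subset\D^{2}$ be the domain from Theorem \ref{thm:realise} for $X:=c_{0}$, and $\Omega:=\Omega_{0}\times\D^{n-2}$. By \eqref{eq:product} the space $\Hi(\Omega)$ is isometrically isomorphic to $\Hi(\D^{n}\times B_{c_{0}})$. After relabelling the coordinates, $\D^{n}\times B_{c_{0}}$ is $B_{c_{0}}$. The claim follows from Proposition \ref{prop:c0} and Remark \ref{rem:predual} (a).
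\end{proof}

Corollary \ref{cor:unique} (b) shows that the condition $n\geq 2$ is necessary, and part (a) shows that $\Omega$ cannot have a $C^{2}$-boundary. We do not know whether the predual is unique for every bounded convex domain.

Theorem \ref{thm:realise} also rules out other extensions from the disc to general domains. Bourgain proved that $\Hi(\D)$ is a Grothendieck space \cite{bourgain83} with the Dunford--Pettis property \cite{bourgain84}, and $G(\D)$ has the approximation property by Fej\'er's theorem.

\begin{cor}
There is a pseudoconvex domain $\Omega\subset\D^{2}$ such that
\begin{enumerate}
\item[(a)] $\Hi(\Omega)$ and $G(\Omega)$ fail the approximation property, and
\item[(b)] $\Hi(\Omega)$ is not a Grothendieck space and fails the Dunford--Pettis property.
\end{enumerate}
\end{cor}
\begin{proof}
Let $X_{0}$ be a separable Banach space without the approximation property \cite{enflo}. We apply Theorem \ref{thm:realise} to $X:=X_{0}\oplus c_{0}\oplus\ell^{2}$ and set $U:=\D^{2}\times B_{X}$. The isometry $R$ preserves bounded pointwise convergence, so it is the adjoint of an isometric isomorphism $G(\Omega)\to G(U)$. The inclusion $X'\to\Hi(U)$ and the map that sends $H\in\Hi(U)$ to the derivative of $H(0,\cdot)$ at $0$ are weak$^{\ast}$-continuous contractions, and their composition is the identity of $X'$. Hence $X'$ is complemented in $\Hi(\Omega)$ and $X$ in $G(\Omega)$. Both $X$ and $X'$ fail the approximation property, which gives (a). Part (b) holds because $\ell^{1}$ and $\ell^{2}$ are complemented in $X'$.
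\end{proof}

\begin{thebibliography}{99}

\bibitem{amarlederer} E.~Amar and A.~Lederer. Points expos\'es de la boule unit\'e de $\Hi(D)$. \emph{C. R. Acad. Sci. Paris S\'er. A}, 272:1449--1452, 1971.

\bibitem{ando} T.~Ando. On the predual of $\Hi$. \emph{Comment. Math. Special Issue}, 1:33--40, 1978.

\bibitem{adgm} R.~Aron, V.~Dimant, L.C.~Garc\'ia-Lirola, and M.~Maestre. Linearization of holomorphic Lipschitz functions. \emph{Math. Nachr.}, 297:3024--3051, 2024.

\bibitem{behrens} M.~Behrens. The maximal ideal space of algebras of bounded analytic functions on infinitely connected domains. \emph{Trans. Amer. Math. Soc.}, 161:359--379, 1971.

\bibitem{blechermagajna} D.P.~Blecher and B.~Magajna. Duality and operator algebras: automatic weak$^{\ast}$ continuity and applications. \emph{J. Funct. Anal.}, 224:386--407, 2005.

\bibitem{bourgain83} J.~Bourgain. $\Hi$ is a Grothendieck space. \emph{Studia Math.}, 75:193--216, 1983.

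\bibitem{bourgain84} J.~Bourgain. New Banach space properties of the disc algebra and $\Hi$. \emph{Acta Math.}, 152:1--48, 1984.

\bibitem{ccg} F.~Cabello S\'anchez, J.M.F.~Castillo, and R.~Garc\'ia. Polynomials on dual-isomorphic spaces. \emph{Ark. Mat.}, 38:37--44, 2000.

\bibitem{colegamelin} B.J.~Cole and T.W.~Gamelin. Tight uniform algebras and algebras of analytic functions. \emph{J. Funct. Anal.}, 46:158--220, 1982.

\bibitem{cooper} J.B.~Cooper. \emph{Saks spaces and applications to functional analysis}. North-Holland, Amsterdam, 1978.

\bibitem{davidsonwright} K.R.~Davidson and A.~Wright. Operator algebras with unique preduals. \emph{Canad. Math. Bull.}, 54:411--421, 2011.

\bibitem{drw} K.~de~Leeuw, W.~Rudin, and J.~Wermer. The isometries of some function spaces. \emph{Proc. Amer. Math. Soc.}, 11:694--698, 1960.

\bibitem{dineen} S.~Dineen. \emph{Complex analysis on infinite dimensional spaces}. Springer, London, 1999.

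\bibitem{enflo} P.~Enflo. A counterexample to the approximation problem in Banach spaces. \emph{Acta Math.}, 130:309--317, 1973.

\bibitem{godefroy} G.~Godefroy. Existence and uniqueness of isometric preduals: a survey. In \emph{Banach space theory}, Contemp. Math. 85, pages 131--193. Amer. Math. Soc., Providence, RI, 1989.

\bibitem{kaupupmeier} W.~Kaup and H.~Upmeier. Banach spaces with biholomorphically equivalent unit balls are isomorphic. \emph{Proc. Amer. Math. Soc.}, 58:129--133, 1976.

\bibitem{kennedyyang} M.~Kennedy and D.~Yang. A non-self-adjoint Lebesgue decomposition. \emph{Anal. PDE}, 7:497--512, 2014.

\bibitem{ks} K.~Kruse and F.L.~Schwenninger. On equicontinuity and tightness of bi-continuous semigroups. arXiv preprint, October 2021.

\bibitem{lz} S.~Lassalle and I.~Zalduendo. To what extent does the dual Banach space $E'$ determine the polynomials over $E$? \emph{Ark. Mat.}, 38:343--354, 2000.

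\bibitem{mujica} J.~Mujica. Linearization of bounded holomorphic mappings on Banach spaces. \emph{Trans. Amer. Math. Soc.}, 324:867--887, 1991.

\bibitem{nagasawa} M.~Nagasawa. Isomorphisms between commutative Banach algebras with an application to rings of analytic functions. \emph{K\=odai Math. Sem. Rep.}, 11:182--188, 1959.

\bibitem{ng} K.-F.~Ng. On a theorem of Dixmier. \emph{Math. Scand.}, 29:279--280, 1971.

\bibitem{pfitzner} H.~Pfitzner. Separable L-embedded Banach spaces are unique preduals. \emph{Bull. Lond. Math. Soc.}, 39:1039--1044, 2007.

\bibitem{phelps} R.R.~Phelps. \emph{Lectures on Choquet's theorem}. Springer, Berlin, 2nd edition, 2001.

\bibitem{range} R.M.~Range. \emph{Holomorphic functions and integral representations in several complex variables}. Springer, New York, 1986.

\bibitem{rudin} W.~Rudin. \emph{Function theory in the unit ball of $\C^{n}$}. Springer, New York, 1980.

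\bibitem{sibony} N.~Sibony. Prolongement des fonctions holomorphes born\'ees et m\'etrique de Carath\'eodory. \emph{Invent. Math.}, 29:205--230, 1975.

\bibitem{ueda} Y.~Ueda. On peak phenomena for non-commutative $\Hi$. \emph{Math. Ann.}, 343:421--429, 2009.

\bibitem{wiweger} A.~Wiweger. Linear spaces with mixed topology. \emph{Studia Math.}, 20:47--68, 1961.

\bibitem{wojtaszczyk} P.~Wojtaszczyk. On projections in spaces of bounded analytic functions with applications. \emph{Studia Math.}, 65:147--173, 1979.

\bibitem{zalcman} L.~Zalcman. Bounded analytic functions on domains of infinite connectivity. \emph{Trans. Amer. Math. Soc.}, 144:241--269, 1969.

\end{thebibliography}
\end{document}
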